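\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\renewcommand{\SS}{\mathbb{S}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\defin}[1]{\textbf{#1}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1: #2.}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{corIntro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title[Stable existence of Liouville structures]{Stable existence of
Liouville domains and cobordisms in higher dimensions}
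\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension $2n\ge 6$, each compact connected almost
complex manifold with nonempty boundary becomes a Liouville domain after
connected sum with enough copies of $\SS^n\times\SS^n$. There is no
condition on the indices of its handles, on its fundamental group, or on
the number of its boundary components. The same holds for cobordisms, with
an arbitrary contact structure, tight or not, prescribed on the concave
end. The proof starts from the Liouville domains with disconnected boundary
of Massot, Niederkr\"uger and Wendl and alternates between two operations:
passing to a Donaldson hypersurface that contains a prescribed Weinstein
domain, and exchanging that domain for another filling of its boundary.
\end{abstract}

\maketitle

\section*{Introduction}

A Weinstein domain of dimension $2n$ is almost complex and is built from
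handles of index at most~$n$. For $n\ge3$, Eliashberg \cite{EliStein} proved
that these are the only restrictions on its topology. Liouville domains need
not obey the bound on the index. McDuff \cite{McD} found four-dimensional
ones with disconnected boundary, Geiges \cite{Gei} and Mitsumatsu \cite{Mit}
added examples in dimensions six and four, and Massot, Niederkr\"uger and
Wendl \cite{MNW} constructed them in all dimensions from lattices in solvable
Lie groups. These examples are very special, and they raise the question of
whether a Liouville structure imposes any condition on a manifold with
boundary beyond being almost complex. We show that from dimension six onward
it does not, provided manifolds are considered up to stable diffeomorphism.

\begin{definition}
The \defin{$k$-th stabilization} of a connected stably complex
$2n$-manifold $W$ is the interior connected sum
$W_k:=W\,\#\,k(\SS^n\times\SS^n)$. Each new summand carries the stable
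framing of $\SS^n\times\SS^n\subset\RR^{2n+1}$.
\end{definition}

\begin{maintheorem}\label{thm:main}
Let $n\ge3$, and let $W$ be a compact connected stably complex
$2n$-manifold with $\p W=\p_-W\sqcup\p_+W$ and $\p_+W\ne\emptyset$. Let
$\xi_-$ be any contact structure on the possibly empty manifold $\p_-W$ that
induces its stable complex structure. Then for all sufficiently large $k$,
the manifold $W_k$ is a Liouville cobordism with concave end $(\p_-W,\xi_-)$
and convex end $\p_+W$, inducing the given stable complex structure.
\end{maintheorem}

The case $\p_-W=\emptyset$ determines the stable diffeomorphism types of
Liouville domains.

\begin{corIntro}\label{cor:domains}
A compact connected manifold $W$ of dimension $2n\ge6$ with nonempty
boundary is stably diffeomorphic to a Liouville domain if and only if it is
almost complex. In that case some Liouville domain with the same boundary is
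homotopy equivalent to $W\vee\SS^n\vee\dots\vee\SS^n$.
\end{corIntro}

This applies, for instance, to $[0,1]\times M$ for every closed almost
contact manifold~$M$, to every compact domain in $\RR^{2n}$, and to the
complement of a ball in every closed almost complex manifold. It is false in
dimension four, where a Liouville domain bounded by $\SS^3$ must be a ball
\cite{Gro,EliFill}. The next two statements do not mention stabilization.

\begin{corIntro}\label{cor:boundaries}
Let $M_1,\dots,M_r$, with $r\ge1$, be closed connected stably complex
manifolds of dimension $2n-1\ge5$, and let $(Y,\xi)$ be a closed contact
manifold of the same dimension, possibly empty. Then there is a connected
Liouville cobordism from $(Y,\xi)$ whose convex end is diffeomorphic to
$M_1\sqcup\dots\sqcup M_r$.
\end{corIntro}

\begin{corIntro}\label{cor:groups}
In each dimension $2n\ge6$, every homomorphism between finitely presented
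groups occurs as $\pi_1(\p W)\to\pi_1(W)$ for some Liouville domain $W$ with
connected boundary.
\end{corIntro}

For a Weinstein domain of these dimensions the boundary is connected and the
homomorphism is bijective. Moreover, Bowden, Crowley and Stipsicz \cite{BCS}
found a bordism obstruction to Weinstein fillability, which is nonzero for
many exotic spheres. Corollary~\ref{cor:boundaries} shows that no such
obstruction survives for Liouville fillings.

The closest earlier result is the theorem of Eliashberg and Murphy
\cite{EMu}, which makes an almost complex cobordism Liouville without any
stabilization, and even prescribes its convex end. It needs a nonempty
\emph{overtwisted} concave end, so it produces no Liouville domains. In
another direction, Ajij, Chakraborty and Sen \cite{ACS} used Donaldson
hypersurfaces in Liouville domains to show that every closed oriented
odd-dimensional manifold is dominated by a Liouville fillable one.

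Theorem~\ref{thm:main} falls short of a full existence $h$-principle in two
respects. We prescribe only the stable class of the almost complex
structure. More seriously, we do not prove that one can take $k=0$, and we
have no bound on~$k$. The extra summands are the middle-dimensional homology
of a Donaldson hypersurface.

Our main geometric tool is the following result, which we state here in its
simplest form.

\begin{maintheorem}\label{thm:introHyp}
Let $m\ge3$, let $A$ be a Liouville domain of dimension $2m+2$ and $P$ a
Weinstein domain of dimension $2m$, and let $f\colon P\to A$ be a map such
that $f^*TA$ and $TP$ are stably isomorphic as complex bundles. After
Liouville homotopies of $A$ and $P$, there is a properly embedded real
codimension two submanifold $V\subset A$ that is a Liouville domain and
contains $P$ as a Liouville subdomain in the homotopy class of~$f$. The pair
$(A,V\cup\p A)$ is $m$-connected.
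\end{maintheorem}

Apart from the presence of $P$, this is a version of Donaldson's theorem
\cite{Don} for manifolds with contact boundary, due to Presas \cite{Pre};
see also \cite{IMP,Moh}. Gayet \cite{Gay} showed that prescribed affine
hypersurfaces appear in small balls of high degree hypersurfaces. We need
$P$ to have a fixed size, to be homotopically essential and, in the complete
statement, to reach out to the boundary.

Theorem~\ref{thm:introHyp} is useful because $\p P$ may have other fillings.
Combining Lazarev's stacking of Weinstein cobordisms \cite{Laz} with the
examples of \cite{MNW}, we find such fillings in which a given sphere
becomes contractible. Exchanging $P$ for one of them adds a cell to the pair
$(V,\p V)$, at the price of the two dimensions lost in passing from $A$
to~$V$. Starting in a very large dimension, we can therefore prescribe the
low-dimensional homotopy type of the pair. One last exchange, which involves
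an open book of $\p_+W$, corrects the bordism class. Kreck's modified
surgery \cite{Kre}, used for Stein fillings in \cite{BCS}, then identifies
the resulting manifold.

\subsection*{Organization}
In \S\ref{sec:matching} we list the results that we quote and prove a lemma
that makes the boundaries of two Weinstein cobordisms agree.
Section~\ref{sec:hyp} proves Theorem~\ref{thm:introHyp} and its version at
the boundary. In \S\ref{sec:models} we construct Liouville domains with
prescribed low-dimensional topology, and \S\ref{sec:proof} contains the
proofs of Theorem~\ref{thm:main} and the corollaries.

\subsection*{Notation}
A Liouville cobordism is a compact manifold $V$, not necessarily connected,
with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the dual
vector field $Z$ points inward along $\p_-V$ and outward along $\p_+V$. It
is a Liouville domain if $\p_-V=\emptyset$, and then $\widehat V$ denotes
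its completion. We put $d^cf:=df\circ J$.

Let $X$ be a finite complex with a stable complex vector bundle $\tau$; if
$X$ is a stably complex manifold we take $\tau=TX$. A manifold
\defin{over $X$} is a compact manifold $V$ with a map $f\colon V\to X$ and a
stable isomorphism $TV\cong f^*\tau$. If $V$ is symplectic or contact, this
isomorphism must induce its natural stable complex structure. A Liouville
cobordism is \defin{over $(X,X')$} if in addition $f(\p_+V)\subset X'$.
The corresponding bordism groups are $\Omega_*(X)$ and $\Omega_*(X,X')$.

A map is \defin{$c$-connected} if it is bijective on $\pi_j$ for $j<c$ and
surjective for $j=c$. All pushouts are homotopy pushouts, so that a pushout
of a $c$-connected map is $c$-connected.

\section{Matching contact boundaries}\label{sec:matching}

\subsection{Results from the literature}

The map $SO(2m)/U(m)\to SO/U$ is $(2m-1)$-connected. Stable complex
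structures therefore come from almost contact structures on
$(2m-1)$-manifolds, and from almost complex structures on $2m$-manifolds
without closed components. For the same reason, the following theorem can be
stated in terms of stable structures.

\begin{theorem}[{\cite{EliStein}, \cite[Chapters 11 and 13]{CE}}]
\label{thm:weinstein}
\ \begin{itemize}
\item[(a)] Suppose a stably complex cobordism of dimension $2m\ge6$ has only
handles of index at most $m$, and its concave end has a contact structure
that induces the stable complex structure. Then it has a Weinstein structure
that induces these data.
\item[(b)] Every Weinstein domain is homotopic to a Stein domain. The
homotopy yields a diffeomorphism of completions that preserves the Liouville
forms up to the differential of a compactly supported function.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:contact}
Let $Y$ be a closed manifold of dimension $2m-1\ge5$.
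\begin{itemize}
\item[(a)] Each almost contact structure on $Y$ is homotopic to a contact
structure that is overtwisted on every component \cite{BEM}.
\item[(b)] Each contact structure on $Y$ is supported by an open book with
Weinstein pages \cite{Gir,HH}.
\item[(c)] Suppose $\xi_0$ is overtwisted on every component and is joined
to a contact structure $\xi_1$ by a path of almost contact structures. Then
$[0,1]\times Y$ is a Weinstein cobordism from $\xi_0$ to $\xi_1$, with
almost complex structure homotopic to the one given by the path \cite{CMP}.
\end{itemize}
\end{theorem}

In (c), the homotopy class of the path can be prescribed because, by
\cite{BEM}, every loop of almost contact structures at $\xi_0$ is homotopic
to a loop of contact structures.

\begin{theorem}\label{thm:surgery}
\ \begin{itemize}
\item[(a)] Let $V$ be a manifold over $X$ of dimension $d\ge5$. Interior
surgeries over $X$ on spheres of dimension less than $\lfloor d/2\rfloor$
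make $V\to X$ a $\lfloor d/2\rfloor$-connected map
\cite[Proposition 4]{Kre}. Here adding a disjoint sphere counts as a
surgery.
\item[(b)] If $D$ is a cobordism of dimension $2n\ge6$ and $(D,\p_+D)$ is
$(n-1)$-connected, then $D$ is built on $\p_-D$ from handles of index at
most~$n$ \cite{Wal}.
\item[(c)] Let $V,V'$ be connected $2n$-manifolds over $X$, $n\ge3$, with
the same boundary, that are bordant over $X$ relative to the boundary. If
their maps to $X$ are $n$-connected, then for some $a$ and $b$ the identity
of the boundary extends to a diffeomorphism $V_a\to V'_b$ over~$X$
\cite[Theorem 2]{Kre}.
\end{itemize}
\end{theorem}

We will also use that for every $q\ge1$ there is a Liouville domain
\begin{equation}\label{eq:MNW}
Q^{2q}\cong M^{2q-1}\times[-1,1],\qquad\text{$M$ closed and connected}
\end{equation}
\cite{MNW}. It comes from a left-invariant Liouville pair on a compact
quotient $M$ of a Lie group. In a left-invariant frame the coefficients of
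its symplectic form depend only on the interval coordinate, so $TQ$ is a
trivial symplectic bundle.

\subsection{A matching lemma}

The next lemma is a variation on \cite[Theorem 1.1]{Laz} that keeps track of
bordism classes.

\begin{lemma}\label{lemma:matching}
Let $T$ be a stably complex cobordism of dimension $2m\ge6$ from $Y_-$ to
$Y_+$, either of which may be empty. Suppose $Y_\pm$ carry contact
structures that induce the stable complex structure. Then there are a
contact manifold $Y$ and Weinstein cobordisms $U$ from $Y_-$ to $Y$ and $C$
from $Y_+$ to $Y$, both over $T$, such that:
\begin{itemize}
\item[(i)] the structures over $T$ agree on $Y$ and are the given ones
on~$Y_\pm$;
\item[(ii)] the map $U\to T$ is $m$-connected;
\item[(iii)] $T\cup C$ is bordant to $U$ over $T$ relative to the boundary.
\end{itemize}
\end{lemma}

\begin{proof}
Write $T=T_0\cup_{Y'}T_1$, where $T_0$ consists of the handles of index at
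most $m$ in a decomposition built on $Y_-$. The inclusion $T_0\subset T$ is
$m$-connected. Let $C_0$ be $T_1$ turned upside down. It is a cobordism over
$T$ from $Y_+$ to $Y'$ with handles of index less than $m$, and
$T_1\times[0,1]$ provides a bordism from $T\cup C_0$ to $T_0$.
Theorem~\ref{thm:weinstein} makes $T_0$ and $C_0$ Weinstein. They induce
contact structures $\xi'$ and $\xi''$ on $Y'$ with the same stable complex
structure.

Thus $[0,1]\times Y'$ is stably complex, and almost complex near its
boundary. The fibration $SO(2m)/U(m)\to SO(2m+2)/U(m+1)\to\SS^{2m}$ shows
that there is one integer obstruction on each component to making it almost
complex. This integer is $(e-c_m)/2$, where $e$ and $c_m$ are the relative
Euler and top Chern numbers. A connected sum with $\SS^m\times\SS^m$ changes
$e$ by $2(-1)^m$ and preserves $c_m$. Stabilizing $T_0$ next to a component
of $Y'$ therefore changes the obstruction by $\pm1$, and stabilizing $C_0$
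changes it by $\mp1$. Neither operation affects the bound on the indices,
the bordism classes or the $m$-connectedness of $T_0\to T$. So we may assume
that the stable identification of $\xi'$ with $\xi''$ comes from a path of
almost contact structures.

By Theorem~\ref{thm:contact} there are Weinstein structures $E'$ and $E''$
on $[0,1]\times Y'$, in the product stable class, that go from one and the
same overtwisted structure to $\xi'$ and $\xi''$. The stable manifolds of
the critical points of each meet the concave end in a compact finite union
of isotropic submanifolds. A generic contact isotopy makes these two sets
disjoint, because $2(m-1)<2m-1$. Following Lazarev, we attach both sets of
handles at once and obtain a Weinstein cobordism
\[
E=E'\cup D'=E''\cup D''.
\]
Here $D'$ consists of the handles of $E''$ and $D''$ of those of $E'$, so
both are smoothly trivial. Hence the structure over $T$ extends from $Y'$ to
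$E$, uniquely up to homotopy, and $D'$ and $D''$ are diffeomorphic over $T$
relative to their boundaries. Put $U:=T_0\cup D'$ and $C:=C_0\cup D''$.
\end{proof}

\section{Hypersurfaces through a given Weinstein domain}\label{sec:hyp}

\subsection{Statement}

\begin{definition}
A \defin{Weinstein pair} $(P,F)$ consists of a Weinstein domain $F$,
possibly empty, and a Weinstein domain $P$ obtained from $F\times\DD^2$ by
attaching Weinstein handles away from the skeleton $K$ of the page
$F\times\{1\}$. After shrinking this page we regard $F$ as a hypersurface
in~$\p P$.

The pair is \defin{inserted} in a Liouville domain $V$ of the same dimension
if, after a Liouville homotopy, $P$ is a Liouville subdomain of the interior
of $V$ and the Liouville trajectories starting in some neighborhood of $K$
in $\p P$ all reach $\p V$.
\end{definition}

If $F=\emptyset$, then $P$ is any Weinstein domain. By following the
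trajectories, an insertion defines a homotopy class of maps
$(P,F)\to(V,\p V)$. The following result contains
Theorem~\ref{thm:introHyp}.

\begin{theorem}\label{thm:hyp}
Let $m\ge3$, let $(A,\lambda)$ be a Liouville domain of dimension $2m+2$,
and let $(P,F)$ be a possibly empty Weinstein pair of dimension $2m$ with a
map $f\colon(P,F)\to(A,\p A)$ and a stable complex isomorphism
$TP\cong f^*TA$. After a Liouville homotopy of $A$, there is a properly
embedded $2m$-manifold $V\subset A$ such that:
\begin{itemize}
\item[(a)] $(V,\lambda|_V)$ is a Liouville domain with trivialized normal
bundle, and its class in $\Omega_{2m}(A,\p A)$ is zero;
\item[(b)] the pair $(A,V\cup\p A)$ is $m$-connected;
\item[(c)] $(P,F)$ is inserted in $V$, and the resulting structure over
$(A,\p A)$ is homotopic to the given one.
\end{itemize}
\end{theorem}

We will embed $P\times\CC$ in $A$ and add to a Donaldson section an
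exponentially large holomorphic section that vanishes on $P\times\{0\}$.
Uniform transversality is lost where the two terms are comparable. We make
everything exactly holomorphic there, so that Sard's theorem suffices. If
$P$ is empty, \S\ref{subsec:model} can be skipped except for the choice
of~$J$, and one takes $O=\emptyset$ and $\lambda'=\lambda$.

\subsection{The holomorphic model}\label{subsec:model}

Let $\lambda_0$ be the product Liouville form on $\widehat P\times\CC$,
where $\CC$ has the radial form and the coordinate $z$. For a subset $N$ of
the contact boundary of $\widehat P\times\CC$, let $\cone(N)$ be the union
of the Liouville trajectories through~$N$.

\begin{lemma}\label{lemma:embed}
There is a neighborhood $N$ of $K\times\{0\}$ in the contact boundary with
the following property. For each compact set
$\Theta\subset\widehat P\times\CC$, some neighborhood of
$\Theta\cup\cone(N)$ has an embedding $j$ into $\widehat A$ such that
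$j^*\lambda=\kappa(\lambda_0+d\gamma)$, where $\kappa>0$ is constant and
$\gamma$ vanishes outside a compact set. The embedding takes the end of
$\cone(N)$ into the end of $\widehat A$, and it represents $f$ with its
bundle isomorphism.
\end{lemma}

\begin{proof}
Let $L$ be the union of $\cone(K\times\{0\})$ and the skeleton of
$\widehat P\times\CC$. It suffices to embed a neighborhood of $L$ that is
conical at infinity. Such a neighborhood contains $\cone(N)$ for small $N$,
and the backward Liouville flow moves $\Theta$ into it while preserving
$\cone(N)$.

Since $P$ and $F$ have the homotopy types of complexes of dimensions $m$ and
$m-1$, the stable isomorphism comes from isomorphisms of $TP\oplus\CC$ with
$f^*TA$ and of $TF\oplus\CC$ with the pullback of the contact hyperplanes.
By general position and Gromov's $h$-principle for contact embeddings of
open manifolds in codimension two \cite[12.3.1]{EMi}, the contactization
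$F\times(-1,1)$ embeds in $\p A$ with trivial normal bundle, in the formal
class given by $f$. Passing to symplectizations embeds a conical
neighborhood of the end of~$L$. If $P=F\times\DD^2$, then
$L=K\times[0,\infty)\times\{0\}$ in $\widehat F\times\CC\times\CC$. In this
case we are done, since a neighborhood of the ray $[0,\infty)\subset\CC$ can
be pushed symplectically into a neighborhood of $[1,\infty)$ by a map that
is the identity far out.

Each further handle adds to $L$ an open isotropic disk of dimension at most
$m$, all but a compact subdisk of which is already embedded. As
$2m<\dim A$, the relative $h$-principle for subcritical isotropic embeddings
\cite[12.4.1]{EMi} embeds this subdisk in the prescribed formal class, and
generically it avoids the rest of $L$. The cohomological condition needed
for a $2$-disk holds by Stokes' theorem. For a $1$-handle, we insert small
loops in the arc to adjust the integral of $\lambda$ so that $\gamma$
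extends over it. The isotropic neighborhood theorem then extends the
embedding to a thinner neighborhood of the new set~$L$.
\end{proof}

Using Theorem~\ref{thm:weinstein}(b), we now assume that $P$ is Stein. This
changes $\lambda_0$ by an exact form that vanishes near the end of
$\cone(N)$ if $N$ is small, so the lemma remains valid. We have a strictly
plurisubharmonic function $\psi_P$ near $P=\{\psi_P\le c\}$, and
\[
\lambda_0=-d^c\psi,\qquad \psi:=\psi_P+\tfrac14\abs z^2,
\]
near the compact set $\{\psi\le c\}$. Apply the lemma with $\Theta$ a
neighborhood of this set. Rescale $\lambda$ and subtract from it the
differential of a cutoff of $\gamma$. We can then regard a neighborhood of
$\{\psi\le c\}\cup\cone(N)$ as a subset of $\widehat A$ on which
$\lambda=\lambda_0$.

View $N$ as a subset of the level $\{\psi=c\}$. Its trajectories escape to
infinity, so it is a local section of the symplectization formed by all
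escaping trajectories of $\widehat A$. After shrinking $N$, we extend it by
a partition of unity to a global section lying above $\{\psi<c\}$. We
replace $A$ by the domain that this section bounds. Thus
\[
\{\psi<c\}\subset\operatorname{Int}A,\qquad
A=\{\psi\le c\}\text{ near }N.
\]

Choose a function $b$ with values in $[0,1]$ that equals $1$ near
$K\times\{0\}\subset N$ and is supported in a small neighborhood of this
set. For small $\epsilon>0$ put
\[
\rho:=\psi-\epsilon b-c+\epsilon/2,\qquad \delta:=\epsilon/10,\qquad
O:=\{\rho<4\delta\},\qquad \lambda':=\lambda+\epsilon\,d^cb .
\]
Then $\rho$ is strictly plurisubharmonic, $O$ is a relatively compact Stein
open set, and $\lambda'=-d^c\rho$ near $\overline O$. We record that
\begin{equation}\label{eq:inserted}
\{\psi\le c-\epsilon\}\cup\{b=1,\ \psi\le c\}\subset\{\rho<-2\delta\}.
\end{equation}

The set $\overline O$ meets $\p A$ only in $\supp b$. There the Liouville
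field $Z$ of $\lambda$ is the gradient of $\psi$ and hence orthogonal to
$\p A$. We can therefore extend the complex structure from a neighborhood of
$\overline O\cup\supp b$ to a $d\lambda$-compatible almost complex structure
$J$ on $\widehat A$ for which $Z$ is everywhere orthogonal to $\p A$. Then
the contact structure $\xi$ on $\p A$ equals $T\p A\cap J(T\p A)$, the
boundary is strictly $J$-convex, and $J$ is also compatible with the
symplectic form $d\lambda'$.

\subsection{Uniformly transverse sections}

We give the trivial Hermitian line bundle the connection
$\nabla=d-ik\lambda'$, and measure lengths and norms with the metric
$k\,d\lambda'(\cdot,J\cdot)$. On $O$, the holomorphic sections are the
products of $e^{-k\rho}$ with holomorphic functions. The letter $C$ denotes
constants independent of $k$ and of the number $\eta$ below.

\begin{lemma}\label{lemma:section}
There is $\eta>0$ such that for all large $k$ there is a section $s$ with:
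\begin{itemize}
\item[(i)] $\abs s,\abs{\nabla s},\abs{\nabla^2s}\le C$ and
$\abs{\dbar s},\abs{\nabla\dbar s}\le Ck^{-1/2}$;
\item[(ii)] $\abs s+\abs{\p s}\ge\eta$ on $A$, and
$\abs s+\bigl\lvert\p s|_\xi\bigr\rvert\ge\eta$ on $\p A$;
\item[(iii)] $\dbar s=0$ on $\{\rho<3\delta\}$.
\end{itemize}
\end{lemma}

\begin{proof}
As in \cite{Aur02}, we treat (ii) as the avoidance of a set of large
codimension. To achieve it everywhere at once we use the Lov\'asz local
lemma in place of Donaldson's iteration. Put $d:=m+1$.

\step{1}{Peak sections}
For $p\in A$, let $r$ be the distance to $p$. Donaldson's Gaussian section
at $p$ and its products with $d$ rescaled coordinates \cite{Don,Aur97} are
sections $\sigma_{p,0},\dots,\sigma_{p,d}$, supported in
$\{r\le Ck^{1/6}\}$, with
\[
\abs{\nabla^j\sigma_{p,i}}\le Ce^{-r^2/C}\quad(j\le2),\qquad
\abs{\nabla^j\dbar\sigma_{p,i}}\le Ck^{-1/2}e^{-r^2/C}\quad(j\le1).
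\]
On $\{r\le1\}$, the square matrix formed by the jets
$(\sigma_{p,i},\p\sigma_{p,i})$ has a uniformly bounded inverse.

For $p$ in a small fixed neighborhood of $\overline O$ we make a different
choice. Take holomorphic coordinates $\zeta$ centered at $p$, and let $u_p$
be the holomorphic quadratic polynomial for which
$\rho-\operatorname{Re}u_p$ is the Levi form of $\rho$ up to third order.
Multiply $e^{k(u_p-\rho)}$ and $\sqrt k\,\zeta_i\,e^{k(u_p-\rho)}$ by a
cutoff function independent of~$k$. These sections satisfy the same
estimates and the same condition on jets, and their $\dbar$ is
$O(e^{-k/C})$ in every $C^j$-norm. For large $k$, the sections at the
remaining points $p$ vanish on~$O$.

\step{2}{Random coefficients}
Let $\Lambda\subset A$ be a maximal $1$-separated set, and put
\[
s_0:=\sum_{p\in\Lambda}\sum_{i=0}^dc_{p,i}\,\sigma_{p,i},
\]
where the $c_{p,i}$ are independent and uniformly distributed in the unit
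disk. Then (i) holds for $s_0$ and all its partial sums. Put
$D:=\log(1/\eta)$, and for $q\in\Lambda$ let $s_q$ be the partial sum over
the points $p$ within distance $D$ of~$q$. On the unit ball $B_q$ around
$q$, the $C^1$-distance between $s_0$ and $s_q$ is at most $Ce^{-D^2/C}$,
which is less than $\eta/2$ for small~$\eta$.

Let $E_q$ be the event that $\abs{s_q}+\abs{\p s_q}<3\eta$ somewhere on
$B_q\cap A$, or that $\abs{s_q}+\bigl\lvert\p s_q|_\xi\bigr\rvert<3\eta$
somewhere on $B_q\cap\p A$. Choose $\eta$-nets in these two sets, with at
most $C\eta^{-2d}$ and $C\eta^{-(2d-1)}$ points. By (i), the event $E_q$
forces the corresponding quantity to be at most $C\eta$ at some point of a
net. Fix all coefficients except $c_{q,0},\dots,c_{q,d}$. The jet of $s_q$
at a given point then depends on these by a uniformly invertible affine map.
So the probability of being at most $C\eta$ is at most $C\eta^{2d+2}$ at a
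point of the first net, and at most $C\eta^{2d}$ at a point of the second.
Hence $E_q$ has probability at most $C\eta$.

The event $E_q$ is independent of the family of all $E_{q'}$ with $q'$ at
distance more than $2D$ from $q$. This leaves out at most $CD^{2d}$ events.
Since $\eta\log(1/\eta)^{2d}\to0$ as $\eta\to0$, the local lemma
\cite[Chapter 5]{AS} shows that for a small $\eta$ independent of $k$, there
is a choice of coefficients for which no $E_q$ occurs. Then $s_0$ satisfies
(ii) with $2\eta$ in place of~$\eta$.

\step{3}{Holomorphic correction}
The set $\Lambda$ has polynomially many points, so $\dbar s_0$ is
exponentially small on $O$. As in \cite{GP}, H\"ormander's $L^2$-estimate
\cite{Dem} on the Stein manifold $O$ gives a solution of
$\dbar v=\dbar s_0$ with exponentially small $L^2$-norm. By interior
elliptic estimates, $v$ is exponentially small in the $C^2$-norm on
$\{\rho\le7\delta/2\}$. Subtract from $s_0$ the product of $v$ with a cutoff
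function that is supported in this set and equals $1$ on
$\{\rho\le3\delta\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyp}}

The function $z+e^{k\rho}s$ is holomorphic on $\{\rho<3\delta\}$. Choose
$t\in\CC$ with $\abs t\le e^{-k\delta}$ that is a regular value both of this
function and of its restriction to~$\p A$. Let $\beta$ be a cutoff function
that equals $1$ on $\{\rho\le2\delta\}$ and is supported in
$\{\rho<3\delta\}$. Put
\[
s':=s+\beta\,e^{-k\rho}(z-t),\qquad V:=\{s'=0\}\cap A.
\]
On $\{\rho<2\delta\}$ the section $s'$ is holomorphic, and $V$ is a smooth
complex hypersurface transverse to~$\p A$. Outside $\{\rho<\delta\}$ the
difference $s'-s$ is exponentially small in the $C^2$-norm, so there $s'$
satisfies (i) and (ii) of Lemma~\ref{lemma:section} after adjusting $C$
and~$\eta$.

\step{1}{$V$ is a Liouville domain}
Let $\Pi\ne\xi$ be a complex hyperplane at a point of $\p A$. Then $\Pi$ is
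symplectic for $d\lambda$, and the vector dual to $\lambda|_\Pi$ is the
orthogonal projection of $Z$ to $\Pi$ for the metric
$d\lambda(\cdot,J\cdot)$. As $Z$ is an outward normal and
$\Pi\not\subset T\p A$, this vector points strictly outward. This settles
the part of $V$ in $\{\rho<2\delta\}$.

Elsewhere, (i) and (ii) show that $V$ is smooth and that $TV$ is within
$O(k^{-1/2})$ of the complex hyperplane $\ker\p s'$. Along the boundary the
angle between this hyperplane and $\xi$ is bounded below independently of
$k$. Being symplectic and having an outward Liouville vector are open
conditions, so they hold for $TV$ when $k$ is large. The derivative
$\nabla s'$ trivializes the normal bundle, and the preimage under $s'$ of a
generic ray in $\CC$ is a null-bordism over $(A,\p A)$. This proves~(a).

\step{2}{Connectivity}
We use the Morse theoretic proof of the Lefschetz theorem, as in
\cite{Don,Pre}. Choose a function $h$ with $A=\{h\le0\}$ that is strictly
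plurisubharmonic near the regular level $\p A$, and a smooth function $u$ on
$\operatorname{Int}A$ that equals $-\log(-h)$ near $\p A$. The Levi form
$-dd^cu(v,Jv)$ is nonnegative near $\p A$, and hence bounded below on unit
vectors everywhere. With $k$ fixed and $\mu>0$ very small, consider
\[
\varphi:=-\log\abs{s'}^2+\mu u\quad\text{on }\operatorname{Int}A\setminus V.
\]
This function is proper and bounded below. The $1$-form $\nabla s'/s'$ has
differential $-ik\,d\lambda'$, and this gives
\begin{equation}\label{eq:levi}
-dd^c\varphi=2k\,d\lambda'+4\,d\operatorname{Im}(\dbar s'/s')-\mu\,dd^cu .
\end{equation}

We claim that this form is positive on complex lines at every critical point
$x$ of $\varphi$. On $\{\rho<2\delta\}$ the middle term vanishes. At other
points, it is $O(k^{-1/2})$ as soon as $\abs{s'(x)}\ge\eta/4$, so it is
enough to prove this bound. At $x$ we have
$2\operatorname{Re}(\nabla s'/s')=\mu\,du$. If $x$ is at distance at least
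$\eta/C$ from $\p A$, the right side is as small as we like, so
$\abs{\p s'}$ is small by (i), and the bound follows from (ii). If $x$ is
closer to $\p A$, the right side vanishes on the complex hyperplane
$\ker dh\cap\ker d^ch$, so $\p s'$ is small on this hyperplane. For $C$
large, the second inequality of (ii) holds for this hyperplane with
$\eta/2$ in place of $\eta$, and the bound follows again.

At a critical point, the Hessian $H$ of $\varphi$ satisfies
$H(v,v)+H(Jv,Jv)=-dd^c\varphi(v,Jv)>0$. A subspace on which $H\le0$
therefore contains no complex line and has dimension at most $m+1$. After a
small perturbation, $\varphi$ is Morse on any given sublevel set, with
indices at most $m+1$. A generic map of a disk of dimension at most $m$ then
misses the descending manifolds. The upward gradient flow pushes it into an
arbitrarily small neighborhood of $V\cup\p A$. This proves~(b).

\step{3}{$V$ contains $P$}
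On $\{\rho\le-\delta\}$ the equation of $V$ is $z+w=0$, where
$w:=e^{k\rho}s-t$ is exponentially small in the $C^1$-norm. Multiply $w$ by
a cutoff function that vanishes on $\{\rho\le-2\delta\}$ and equals $1$ near
$\{\rho=-\delta\}$. This moves $V$ by an isotopy and keeps it $C^1$-close in
this region to the complex hypersurface $\{z=0\}$, which is transverse to
$\p A$. So (a) and (b) persist.

Now $V$ coincides with $\{z=0\}$ on $\{\rho\le-2\delta\}$. By
\eqref{eq:inserted} it contains
$\{\psi_P\le c-\epsilon\}\times\{0\}$, which is a copy of $P$, together with
the trajectories that lead from a neighborhood of $K$ to $\p A$, provided
$\epsilon$ was chosen small. The trivialization of the normal bundle is
given there by $dz$ up to homotopy. So (c) follows from
Lemma~\ref{lemma:embed}. \qed

\section{Liouville domains with prescribed low-dimensional topology}
\label{sec:models}

\subsection{Exchanging a subdomain}

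For $F\neq\emptyset$, the following operation is related to Avdek's
Liouville connect sum \cite{Avd}.

\begin{lemma}\label{lemma:exchange}
Let $(P,F)$ be inserted in $V$, and let $R\subset\p P$ be a compact domain,
possibly empty, whose trajectories reach $\p V$. Let $V^\circ$ be the
closure of the complement in $V$ of $P$ and of these trajectories, so that
$V\cong V^\circ\cup_{\p P\setminus R}P$.

Suppose $U$ is a Liouville cobordism whose convex end is obtained from
$\p P$ by replacing $R$ with a contact manifold $R'$ having the same germ
along its boundary. Then $V^\circ\cup_{\p P\setminus R}U$ is a Liouville
cobordism from $\p_-U$ to $(\p V\setminus R)\cup R'$.
\end{lemma}

\begin{proof}
Multiply the form on $U$ by a small constant and attach a piece of the
symplectization of $\p_+U$, so that the contact forms on $\p_+U$ and $\p P$
agree near the closure of $\p P\setminus R$. The forward trajectories of $R$
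in $\widehat V$ form a half symplectization $[0,\infty)\times R$. Remove
$P\cup([0,\infty)\times R)$ from $\widehat V$ and glue in
$U\cup([0,\infty)\times R')$. The Liouville forms match, and the end of the
result is a half symplectization of $(\p V\setminus R)\cup R'$.
\end{proof}

\subsection{Models}

Fix a finite CW pair $(X,X')$ with $X$ connected and $X'\neq\emptyset$, and
a stable complex bundle $\tau$ on~$X$.

\begin{definition}
For a Liouville cobordism $V$ over $(X,X')$, let $V^+$ be the pushout
$V\cup_{\p_+V}X'$. We call $V$ a \defin{$c$-model} if the map $V^+\to X$ is
$c$-connected.
\end{definition}

\begin{lemma}\label{lemma:models}
Let $A$ be a Liouville domain of dimension $2m+2\ge8$ that is a $c$-model.
\begin{itemize}
\item[(a)] The hypersurface $V$ of Theorem~\ref{thm:hyp} is a
$\min(c,m)$-model. In fact $V^+\to A^+$ is $m$-connected.
\item[(b)] If $c\le m+1$, then after attaching Weinstein handles we may
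assume that $A$ is still a $c$-model, that $\p A\to X'$ is $m$-connected,
and that $A\to X$ is $\min(c,m)$-connected.
\end{itemize}
\end{lemma}

\begin{proof}
The map $V^+\to A^+$ is a pushout of $V\cup\p A\to A$, which proves (a).

By Theorem~\ref{thm:surgery}(a) there is a cobordism $D$ over $X'$, built on
$\p A$ from handles of index at most $m$, such that $\p_+D\to X'$ is
$m$-connected. It is Weinstein by Theorem~\ref{thm:weinstein}. The space
$D\cup_{\p_+D}X'$ is obtained from $X'$ by attaching cells of dimension at
least $m+2$, so its retraction to $X'$ is $(m+2)$-connected. The map
$(A\cup D)^+\to A^+$ is a pushout of this retraction, so $A\cup D$ is a
$c$-model. Finally, $A\cup D\to(A\cup D)^+$ is a pushout of $\p_+D\to X'$
and hence $m$-connected.
\end{proof}

\subsection{Adding cells}

\begin{proposition}\label{prop:models}
For every $c\ge0$, there are Liouville domains of arbitrarily large
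dimension that are $c$-models of $(X,X')$.
\end{proposition}

\begin{proof}
A ball mapped to a point of $X'$ is a $0$-model. Suppose that $c\ge1$ and
that $A$ is a $(c-1)$-model of dimension $2m+2$, with $m\ge c+2$. We
construct a $c$-model of dimension~$2m$.

By Lemma~\ref{lemma:models} we may assume that $A\to A^+$ is $m$-connected
and that $A\to X$ is $(c-1)$-connected. Since $A$ and $X$ are finite
complexes, we can attach finitely many $c$-cells to $A$, and extend the map
over them, so that it becomes $c$-connected. The resulting map from the
union of $A^+$ and these cells to $X$ is also $c$-connected.

\step{1}{A Liouville domain for each cell}
With $Q$ as in \eqref{eq:MNW}, put
\[
S_c:=\begin{cases}
Q^{2m-c+1}\times(\DD^2)^{(c-1)/2}&\text{if $c$ is odd},\\
Q^{2m-c}\times\DD T^*\SS^1\times(\DD^2)^{(c-2)/2}&\text{if $c$ is even}.
\end{cases}
\]
After rounding corners, this is a Liouville domain of dimension $2m$ with
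trivial tangent bundle. It is diffeomorphic to $B\times\DD^c$ for a closed
connected manifold~$B$. Given one of our cells, trivialize $\tau$ over it.
The projection $S_c\to\DD^c$ then makes $S_c$ a manifold over $X$, and its
boundary a manifold over~$A$.

This boundary is a framed manifold mapping to $\SS^{c-1}$. The framed
bordism group of $\SS^{c-1}$ in degree $2m-1$ is the sum of the stable stems
$\pi^s_{2m-1}$ and $\pi^s_{2m-c}$, so it is finite. Let $r$ be its order,
and let $S$ be the disjoint union of $r$ copies of $S_c$ for each cell. Then
$\p S$ bounds a manifold $T$ over~$A$.

\step{2}{The exchange}
Lemma~\ref{lemma:matching}, applied to $T$ with $Y_-=\emptyset$, gives a
Weinstein domain $P$ and a Weinstein cobordism $C$ from $\p S$ to $\p P$,
both over~$A$. By Theorem~\ref{thm:hyp}, with $F=\emptyset$, there is a
hypersurface $V\subset A$ that contains $P$ with this structure over $A$.
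Lemma~\ref{lemma:exchange} yields the Liouville domain
\[
V':=V^\circ\cup C\cup S .
\]
Its boundary is $\p V$. Its first two pieces are over $A$ and the third is
over $X$, and these structures agree on the overlaps up to homotopy. So $V'$
is over $(X,X')$.

\step{3}{Connectivity}
Both $P$ and $C$ are obtained from $\p P$ by attaching cells of dimension at
least $m$. The inclusions of $V^\circ\cup_{\p V}X'$ into $V^+$ and into
$(V^\circ\cup C)\cup_{\p V}X'$ are therefore $(m-1)$-connected. Since
$V^+\to A^+$ is $m$-connected, it follows that
$(V^\circ\cup C)\cup_{\p V}X'\to A^+$ is $(m-1)$-connected. So is its
pushout
\[
V'^+\to A^+\cup_{\p S}S.
\]
Each component $B\times\DD^c$ of $S$ is obtained from its boundary by
attaching the cell $\{\mathrm{pt}\}\times\DD^c$ and cells of higher
dimension. Hence $A^+\cup_{\p S}S$ is obtained from $A^+$ by attaching our
$c$-cells, each of them $r$ times, and then cells of higher dimension. Its
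map to $X$ is thus $c$-connected, and $V'$ is a $c$-model.
\end{proof}

\section{The existence theorem}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $M:=\p_+W$. We work over the pair $(W,M)$ with $\tau=TW$. By
Proposition~\ref{prop:models} there is an $(n+1)$-model of large dimension.
Repeated use of Theorem~\ref{thm:hyp} with $P=\emptyset$, together with
Lemma~\ref{lemma:models}, reduces its dimension and gives a Liouville domain
$A$ such that
\begin{equation}\label{eq:A}
\begin{gathered}
\dim A=2n+2,\qquad A\text{ is an $(n+1)$-model},\\
\p A\to M\text{ and }A\to W\text{ are $n$-connected}.
\end{gathered}
\end{equation}
A hypersurface in $A$ has the right dimension and the right low-dimensional
homotopy type, but it is null-bordant. We correct this by one more exchange.

\step{1}{Two open books}
By Theorem~\ref{thm:contact}, $M$ has a contact structure in the given
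stable class, supported by an open book with Weinstein page
$(F,\lambda_F)$. We may assume that the monodromy $\phi$ satisfies
$\phi^*\lambda_F-\lambda_F=da$, where $\phi$ and $a$ are supported in the
interior of a Liouville subdomain $F_0\subset\operatorname{Int}F$. For
$\ell\gg\max\abs a$, the manifold $M$ is the union of a standard
neighborhood of the binding and the mapping torus
\[
\bigl(F\times\RR,\ \lambda_F+dt\bigr)\big/
(x,t)\sim\bigl(\phi(x),\,t-2\ell-a(x)\bigr).
\]
The same construction with $\phi=\mathrm{id}$ and $a=0$ gives
$M_0:=\p(F\times\DD^2)$. Consider the domains
\begin{align*}
R&:=\{x\in F_0,\ \ell/2\le t\le3\ell/2\}\subset M_0,\\
R'&:=\{x\in F_0,\ \ell/2\le t\le3\ell/2+a(x)\}\subset M,
\end{align*}
with rounded corners. The closures of their complements are the same contact
manifold $N$, a neighborhood of the union of the binding and the page
$\{t=0\}$. The inclusion $N\subset F\times\DD^2$ is a homotopy equivalence.
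So the structure over $M$ given by $N\subset M$ extends to $F\times\DD^2$.

Let $Z_F$ be the Liouville field of $F$. The backward flow of the contact
vector field $Z_F+(t-\ell)\,\p_t$ moves $R$ and $R'$ into any neighborhood
of the skeleton $K$ of the page $\{t=\ell\}$. Cutting it off gives contact
isotopies of $M_0$ and $M$ with the same effect. The first of these can be
supported arbitrarily close to~$R$.

\step{2}{The Weinstein pair}
Apply Lemma~\ref{lemma:matching} to $T=W$. We obtain Weinstein cobordisms
$U$ from $(\p_-W,\xi_-)$ to some $Y$, and $C$ from $M$ to~$Y$. The stable
manifolds of $C$ meet $M$ in a compact finite union of isotropic
submanifolds. A generic contact isotopy moves this set off $K$, and by
Step~1 a further one moves it off~$R'$.

All handles of $C$ are now attached along $N$, so we can attach them to
$F\times\DD^2$ instead. This gives a Weinstein pair $(P,F)$ with
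\[
Y=(\p P\setminus R)\cup R'.
\]
The structures on $F\times\DD^2$ and $C$ make $P$ a manifold over $W$. This
structure agrees with that of $U$ on $\p P\setminus R$, and both $R$ and
$R'$ are mapped into~$M$.

\step{3}{The exchange}
Up to homotopy, $F$ is a complex of dimension $n-1$, and $P$ is obtained
from it by attaching cells of dimension at most~$n$. By \eqref{eq:A}, the
map $(P,F)\to(W,M)$ therefore lifts to $(A,\p A)$. Theorem~\ref{thm:hyp}
gives a Liouville domain $V$ in which $(P,F)$ is inserted. It is an
$n$-model, and its class in $\Omega_{2n}(W,M)$ is zero.

By Step~1, we may assume that $R$ is so close to $K$ that its trajectories
reach $\p V$. Lemma~\ref{lemma:exchange} now gives a Liouville cobordism
\[
V':=V^\circ\cup U
\]
over $(W,M)$, with concave end $(\p_-W,\xi_-)$.

\step{4}{$V'$ is an $n$-model}
Let $E$ be the pushout of $V^\circ$ and $M$ along $\p V\setminus R$. Then
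\[
V^+=E\cup_{\p P}P\qquad\text{and}\qquad V'^+=E\cup_YU,
\]
and both are obtained from $E$ by attaching cells of dimension at least $n$.
Since $V^+\to W$ is $n$-connected, $E\to W$ and $V'^+\to W$ are
$(n-1)$-connected. The map $U\to W$ is $n$-connected, so $V'^+\to W$ is also
surjective on $\pi_n$. It remains to prove injectivity on $\pi_{n-1}$.

The group $\pi_{n-1}(E)$ surjects onto $\pi_{n-1}(V'^+)$. The kernel of
$\pi_{n-1}(E)\to\pi_{n-1}(W)$ equals the kernel of the map to
$\pi_{n-1}(V^+)$. As $n\ge3$, this is the $\pi_1(E)$-module generated by the
belt spheres of the $n$-handles of~$P$. By general position these spheres
can be taken in $\p P\setminus R\subset U$. They bound disks in $P$, so they
are null-homotopic in $W$, and therefore in $U$, because
$\pi_{n-1}(U)\to\pi_{n-1}(W)$ is injective. Thus the whole kernel dies in
$V'^+$, as required.

\step{5}{The bordism class}
Glue $V'$ to $-W$ along $\p_-W$. We claim that the result represents zero in
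$\Omega_{2n}(W,M)$. Since $V'$ is obtained from $V$ by exchanging $P$ for
$U$, its class is
\[
[V]+\bigl[(-P)\cup_{\p P\setminus R}U\cup_{\p_-W}(-W)\bigr],
\]
and $[V]=0$. In the second term, Lemma~\ref{lemma:matching}(iii) allows us
to replace $U$ by $W\cup C$. The handles of $C$ then cancel against their
copies in $-P$. What is left is $W\cup_{\p_-W}(-W)$, with $-(F\times\DD^2)$
attached along~$N$. The piece $F\times\DD^2$ is mapped into $M$ and does not
affect the class, and $W\times[0,1]$ provides a null-bordism of the rest.
This proves the claim.

In other words, there is a cobordism $D$ over $M$, from $\p_+V'$ to $M$,
such that $V'\cup D$ is bordant to $W$ over $W$ relative to the boundary.

\step{6}{Conclusion}
By Theorem~\ref{thm:surgery}(a), we may assume that $D\to M$ is
$n$-connected. This map restricts to the identity on $M=\p_+D$, so $(D,M)$
is $(n-1)$-connected. By Theorems~\ref{thm:surgery}(b)
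and~\ref{thm:weinstein}(a), $D$ is a Weinstein cobordism on the contact
manifold $\p_+V'$. Hence
\[
V'':=V'\cup D
\]
is a Liouville cobordism from $(\p_-W,\xi_-)$ to $M$. The map
$V''\to V'^+$ is a pushout of $D\to M$, so by Step~4 the map $V''\to W$ is
$n$-connected. In particular $V''$ is connected.

Theorem~\ref{thm:surgery}(c) now gives a diffeomorphism $V''_a\to W_b$ for
some $a$ and $b$. It is the identity on the boundary and preserves the
stable complex structures. A stabilization amounts to attaching two
$n$-handles to the convex end, so by Theorem~\ref{thm:weinstein}(a) every
stabilization of $V''$ is again a Liouville cobordism. Thus $W_k$ is a
Liouville cobordism as required for every $k\ge b$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:domains}]
If $W$ is almost complex, apply Theorem~\ref{thm:main}. Since $\p W$ is
nonempty, $W_k$ is a boundary connected sum of $W$ with $k$ punctured copies
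of $\SS^n\times\SS^n$. This gives its homotopy type. It also shows that $W$
embeds in $W_k$. Conversely, if $W$ is stably diffeomorphic to a Liouville
domain, then some $W_k$ is a stabilization of that domain and hence is
almost complex, and so is~$W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boundaries}]
The complex bordism groups vanish in odd degrees \cite{Mil}, so there is a
stably complex cobordism from $Y$ to $M_1\sqcup\dots\sqcup M_r$. Make it
connected by interior connected sums and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let $G\to H$ be the homomorphism. A regular neighborhood in $\RR^{2n}$ of a
finite presentation complex for $G$ is a framed manifold. Its boundary is
connected, and both have fundamental group $G$. The group $H$ is obtained
from $G$ by adding finitely many generators and relations. Realize these by
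interior framed surgeries on $0$-spheres and circles, and apply
Theorem~\ref{thm:main}. Stabilization does not change fundamental groups.
\end{proof}

\end{document}
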